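\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{examp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\title{Limit laws for nonuniformly hyperbolic systems \\ with no assumption on rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a H\"older observable of a nonuniformly hyperbolic system satisfies the central limit theorem as soon as its Birkhoff sums, divided by $\sqrt n$, are tight along a subsequence. In particular, summable autocorrelations suffice. Otherwise the sums are superdiffusive and have the same limit laws as sums of independent random variables. This holds for every Young tower with integrable return time, and for every ergodic hyperbolic SRB measure of a $C^{1+\alpha}$ diffeomorphism. We also show that slow contraction and expansion can be removed by changing the tower, and we characterise the hyperbolic SRB measures that have a suitable tower with square-integrable return time.
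\end{abstract}

\section{Introduction} \label{sec-intro}

Let $f:M\to M$ be a nonuniformly hyperbolic map with invariant probability measure $\mu$, and let $S_n=\sum_{j=0}^{n-1}v\circ f^j$ be the Birkhoff sums of a H\"older observable of mean zero. The usual route to a limit law for $S_n$ goes through a Young tower~\cite{Young98,Young99}: one finds a uniformly hyperbolic induced map $F=f^r$ and estimates the tails of the return time $r$. Melbourne \& Varandas~\cite{MV} showed that $r\in L^2$ gives the central limit theorem (CLT), its functional version (FCLT) and an iterated FCLT, even if $f$ contracts and expands only at the returns.

The condition $r\in L^2$ concerns the tower rather than the observable, and it can be checked only for special systems. Every ergodic hyperbolic SRB measure has a tower with $r\in L^1$, but in general nothing more is known about $r$. This leaves three questions. What does the CLT really require, and in particular is summability of correlations enough? Which limit laws can occur when the CLT fails? Is slow contraction a feature of the system, or only of the tower?

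The closest earlier results are the following.

\vspace{1ex}
\noindent(a) Slow contraction has been handled one limit theorem at a time. Besides~\cite{MV}, see Cuny, Dedecker, Korepanov \& Merlev\`ede~\cite{CDKM} for the almost sure invariance principle and Fleming-V\'azquez~\cite{FV} for rates in the FCLT. These papers need at least two moments of $r$.

\vspace{1ex}
\noindent(b) Gou\"ezel~\cite{G10} proved that Birkhoff sums for Gibbs--Markov maps converge in distribution only in the ways that independent sums do. This concerns the quotient of $F$. Inducing theorems, as in~\cite{G04}, transfer limit laws from $F$ to $f$; we need the other direction as well.

\vspace{1ex}
\noindent(c) For ergodic Harris chains, Chen~\cite{Chen} proved that tightness of $S_n/\sqrt n$ implies the CLT. This is the probabilistic model for our main theorem. See also Peligrad~\cite{Peligrad}, and Esseen \& Janson~\cite{EJ} for martingale differences.

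\vspace{1ex}
\noindent(d) For general diffeomorphisms, Buzzi, Crovisier \& Sarig~\cite{BCS} prove the CLT under strong positive recurrence, which forces exponential tails. The problem of recovering a tower from statistical information was raised for expanding maps by Alves, Freitas, Luzzatto \& Vaienti~\cite{AFLV}; see also~\cite{AMM}.

\vspace{1ex}
We answer the three questions assuming only that $r$ is integrable. Our main result is a dichotomy: for each H\"older observable, either the CLT holds, or
\[
\lim_{n\to\infty}\ \sup_{a}\ \mu\bigl(|S_n-a|\le K\sqrt n\bigr)=0\qquad\text{for every $K>0$.}
\]
So summability of the autocorrelations of $v$ implies the CLT for $v$, with no information about other observables or higher correlations. In the second case, $S_n$ has exactly the limit laws of a sum of independent, identically distributed (i.i.d.) random variables. These results apply to all ergodic hyperbolic SRB measures and hyperbolic equilibrium states, in any dimension and with no dominated splitting. They fail without hyperbolicity (Example~\ref{ex-skew}).

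For the third question, we show that any tower can be replaced by one with exponential contraction and expansion, keeping its moments and tail bounds. Finally, we prove a converse to~\cite{MV} for diffeomorphisms. There is a single smooth function of the point and its Oseledets subspaces whose CLT forces the existence of a tower with $r\in L^2$.

The proof has four steps.
\begin{itemize}
\parskip=-2pt
\item[(i)] \emph{Regenerate}, following Korepanov~\cite{K18}, to make the induced map Bernoulli.
\item[(ii)] \emph{Cut} orbits only at returns from which all forward and backward averages of $r$ are bounded. These are two-sided Pliss times, and they split the orbit into independent blocks, like the regeneration times of Sznitman \& Zerner~\cite{SZ}.
\item[(iii)] \emph{Decompose} the induced observable into an i.i.d.\ part, a bounded martingale difference and a bounded coboundary, by the method of Gordin~\cite{Gordin}.
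\item[(iv)] \emph{Resample} the short blocks, to show that infinite variance of the i.i.d.\ part cannot be hidden by the random time change.
\end{itemize}

Section~\ref{sec-main} contains the statements and two corollaries. The results on towers are proved in Section~\ref{sec-proof} and those on diffeomorphisms in Section~\ref{sec-diffeo}. Section~\ref{sec-example} gives examples and shows the limits of the theorems.

\section{Main results} \label{sec-main}

Let $(M,d_M)$ be a bounded metric space and $f:M\to M$ a measurable map preserving a Borel probability measure $\mu$. We describe towers symbolically. Let $\cA$ be a countable alphabet, $F$ the left shift on $Y=\cA^\Z$, and $\nu$ an $F$-invariant probability measure. Let $r:\cA\to\Z^+$, viewed as a function of $y_0$, and let $\pi:Y\to M$ be measurable. Pointwise statements about $\pi$ are required only on an invariant set of full measure.

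Write $\bar\nu$ for the marginal of $\nu$ on $\bar Y=\cA^\N$, and $s(y,y')\ge0$ for the first index at which $y,y'\in\bar Y$ differ. We call these data a \emph{tower model} for $(f,\mu)$ if the following hold for some $C\ge1$ and $\gamma\in(0,1)$.
\begin{itemize}
\item[(A1)] $r\in L^1$, $\pi\circ F=f^r\circ\pi$, and $\int\sum_{\ell=0}^{r(y)-1}\delta_{f^\ell\pi y}\,d\nu(y)=\bigl(\int r\,d\nu\bigr)\,\mu$.
\item[(A2)] If $y_i=y_i'$ for $|i|\le s$, then $d_M(f^\ell\pi y,f^\ell\pi y')\le C\gamma^s$ for $0\le\ell<r(y)$.
\item[(A3)] There is $g:\bar Y\to(0,\infty)$ with $\int_{[a]}\phi\,d\bar\nu=\int g(ay)\phi(ay)\,d\bar\nu(y)$ for $a\in\cA$ and bounded measurable $\phi$, and $|\log g(ay)-\log g(ay')|\le C\gamma^{s(y,y')}$.
\end{itemize}

\begin{rmk}
Condition (A3) says that the one-sided shift is Gibbs--Markov with full branches, as in Young's definition. In particular it is ergodic. A system satisfying the hypotheses of~\cite{MV} with full branches has a tower model, obtained by coding the natural extension of the induced map. As in~\cite{MV}, condition (A2) asks for no contraction or expansion between returns.
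\end{rmk}

When $\nu$ is a product measure, we write the model as $(\Omega,\PP,R,\pi)$ and set $\bar R=\E R$. Define the return times $T_k$, $k\in\Z$, by $T_0=0$ and $T_{k+1}-T_k=R(\omega_k)$. Such a model is \emph{exponential} if there are $C\ge1$ and $\theta\in(0,1)$ such that
\begin{equation} \label{eq-E}
d_M(f^\ell\pi\omega,f^\ell\pi\omega')\le C\theta^{\min\{\ell-T_j,\;T_k-\ell\}},\qquad 0\le\ell<T_k,
\end{equation}
whenever $j\le0<k$ and $\omega_i=\omega_i'$ for $j\le i<k$. The exponent in~\eqref{eq-E} counts iterates of $f$, whereas the one in (A2) counts returns.

\begin{thm} \label{thm-model}
If $(f,\mu)$ has a tower model with return time $r$, then it has an exponential model. Its return time $R$ inherits from $r$ each of the following properties:
\begin{itemize}
\parskip=-2pt
\item[(a)] $r\in L^p$, where $p\ge1$;
\item[(b)] $\nu(r>n)=O(n^{-\beta})$, where $\beta>1$;
\item[(c)] $e^{cr^\kappa}\in L^1$ for some $c>0$, where $\kappa\in(0,1]$.
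\end{itemize}
\end{thm}

Now let $v:M\to\R^d$ be H\"older with $\int v\,d\mu=0$, and set $W_n(t)=n^{-1/2}S_{[nt]}$. In an exponential model, the induced observable is $V=\sum_{\ell=0}^{R-1}v\circ f^\ell\circ\pi$. The next theorem is our main result.

\begin{thm} \label{thm-main}
Suppose that $(f,\mu)$ has a tower model. Then exactly one of the following holds.
\begin{itemize}
\item[(a)] The finite-dimensional distributions of $W_n$ converge to those of a Brownian motion with some covariance matrix $\Sigma$. In particular, $n^{-1/2}S_n\to_d N(0,\Sigma)$.
\item[(b)] For every $K>0$, $\ \sup_{a\in\R^d}\mu(|S_n-a|\le K\sqrt n)\to0$ as $n\to\infty$.
\end{itemize}
In any exponential model, \textup{(a)} holds if and only if $V\in L^2$. In that case, $c^T\Sigma c=0$ if and only if $c\cdot v=\phi\circ f-\phi$ a.e.\ for some measurable $\phi$.
\end{thm}

\begin{thm} \label{thm-iid}
Suppose that $(f,\mu)$ has a tower model and that $d=1$.
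\begin{itemize}
\item[(a)] There are $\bar R\ge1$ and i.i.d.\ random variables $\zeta_i$ of mean zero with the following property. For every $b_n\to\infty$ and along every subsequence, $b_n^{-1}S_n$ converges in distribution if and only if $b_n^{-1}\sum_{i=1}^{[n/\bar R]}\zeta_i$ does, and the limits agree. If $V\notin L^2$, we can take $\zeta_1=\E(V\,|\,\omega_0)$.
\item[(b)] If $b_n\to\infty$ and $(S_n-a_n)/b_n$ converges in distribution to a nondegenerate law, then that law is stable.
\end{itemize}
\end{thm}

\begin{cor}[CLT] \label{cor-CLT}
Suppose that $(f,\mu)$ has a tower model. The CLT holds for $v$ if and only if $n^{-1/2}S_n$ is tight along some subsequence. In particular it holds if $\liminf n^{-1/2}\int|S_n|\,d\mu<\infty$, or if $\sum_{n\ge1}\int v\cdot v\circ f^n\,d\mu$ converges.
\end{cor}

\begin{proof}
Tightness along a subsequence excludes case (b) of Theorem~\ref{thm-main}, and it follows from the first moment condition by Markov's inequality. If the series converges, then
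\[
n^{-1}\int|S_n|^2\,d\mu=\int|v|^2\,d\mu+2\sum_{j=1}^{n-1}(1-j/n)\int v\cdot v\circ f^j\,d\mu
\]
is bounded, so the first moment condition holds.
\end{proof}

\begin{cor}[FCLT] \label{cor-FCLT}
Suppose that $(f,\mu)$ has a tower model. Then $W_n$ converges weakly to a Brownian motion, in the topology of uniform convergence on compact intervals, if and only if
\begin{equation} \label{eq-max}
\lim_{K\to\infty}\limsup_{n\to\infty}K^2\mu\Bigl(\max_{j\le n}|S_j|\ge K\sqrt n\Bigr)=0.
\end{equation}
This holds if $|S_n|_p=O(\sqrt n)$ for some $p>2$, and then $\Sigma=\lim n^{-1}\int S_nS_n^T\,d\mu$.
\end{cor}

\begin{proof}
Condition~\eqref{eq-max} excludes case (b), so the finite-dimensional distributions converge.It is also the standard tightness criterion for stationary sequences~\cite{Billingsley}.
It is necessary because the maximum of a Brownian motion has Gaussian tails.
If $|S_n|_p=O(\sqrt n)$ with $p>2$, then $|\max_{j\le n}|S_j|\,|_p=O(\sqrt n)$ by~\cite{Serfling}. This gives~\eqref{eq-max} and the uniform integrability of $|S_n|^2/n$.
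\end{proof}

We turn to smooth systems. Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a closed Riemannian manifold $M$. Let $\mu$ be an ergodic nonatomic invariant measure with no zero Lyapunov exponents, and let $E^s\oplus E^u$ be its Oseledets splitting into stable and unstable subspaces. We assume that
\begin{itemize}
\item[(S)] $\mu$ is an SRB measure (it satisfies Pesin's entropy formula), or an equilibrium state for a H\"older potential.
\end{itemize}
Let $\widehat M$ be the compact manifold of triples $(x,E,E')$, where $E,E'\subset T_xM$ are subspaces with the dimensions of $E^s$ and $E^u$. The derivative of $f$ induces $\hat f:\widehat M\to\widehat M$. The map $x\mapsto(x,E^s(x),E^u(x))$ carries $\mu$ to an $\hat f$-invariant measure $\hat\mu$.

\begin{thm} \label{thm-diffeo}
Under \textup{(S)}, both $(f,\mu)$ and $(\hat f,\hat\mu)$ have tower models. Hence Theorems~\ref{thm-main} and~\ref{thm-iid} and their corollaries apply to all H\"older observables on $M$ and on $\widehat M$.
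\end{thm}

\begin{thm} \label{thm-converse}
Under \textup{(S)}, there is a $C^\infty$ function $v_*:\widehat M\to\R$ of mean zero such that the following are equivalent.
\begin{itemize}
\parskip=-2pt
\item[(i)] $v_*$ satisfies the CLT.
\item[(ii)] $(\hat f,\hat\mu)$ has a tower model with square-integrable return time.
\item[(iii)] Every H\"older observable on $\widehat M$ of mean zero satisfies the FCLT.
\end{itemize}
If $E^s\oplus E^u$ extends continuously to the support of $\mu$, for instance if it is dominated, then the same holds with $(M,f,\mu)$ in place of $(\widehat M,\hat f,\hat\mu)$.
\end{thm}

So when the splitting is dominated, the hypothesis $r\in L^2$ of~\cite{MV} is necessary as well as sufficient for all smooth observables to satisfy the CLT. By Corollary~\ref{cor-CLT}, it follows from summable decay of correlations for smooth observables.

\section{Proof of the results on towers} \label{sec-proof}

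Subsections~\ref{sec-regen} and~\ref{sec-cut} prove Theorem~\ref{thm-model}. Subsection~\ref{sec-decomp} reduces Birkhoff sums to a renewal process, and Subsection~\ref{sec-complete} proves Theorems~\ref{thm-main} and~\ref{thm-iid}. We write $O_P(b_n)$ for random variables that are tight after division by $b_n$.

Twice we use an elementary covering fact: a finite family of intervals has a subfamily with the same union in which each point is covered at most twice.

\subsection{The regeneration step} \label{sec-regen}

This step is due to Korepanov~\cite{K18}; see~\cite{CDKM} for the two-sided version. We include the short proof. Let $\cW$ be the set of nonempty finite words in $\cA$, and let $|w|$ be the length of $w$.

\begin{lemma} \label{lem-regen}
There are $\tau\in(0,1)$ and a probability $P_1$ on $\cW$ such that $P_1(w)\le\tau^{|w|-1}\bar\nu[w]$, and the concatenation of an i.i.d.\ sequence of words with law $P_1$ has law $\bar\nu$.
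\end{lemma}

\begin{proof}
For $h:\bar Y\to(0,\infty)$, put $\|h\|=\sup_{y\ne y'}|\log h(y)-\log h(y')|/\gamma^{s(y,y')}$ and $L_ah(y)=g(ay)h(ay)$. By (A3), $\|L_ah\|\le C+\gamma\|h\|$. Choose $D$ so large that $D'=C+\gamma D<D$. Then choose $\eps>0$ with $\eps e^{D'}\le1-D'/D$, and set $\tau=1-\eps e^{-D'}$.

If $\|h\|\le D'$, then $e^{-D'}\sup h\le\int h\,d\bar\nu\le e^{D'}\inf h$. So $h'=h-\eps\int h\,d\bar\nu$ satisfies $(D'/D)h\le h'\le\tau h$. Also $\|h'\|\le D$, since $t\mapsto\log(e^t-\eps\int h\,d\bar\nu)$ has derivative at most $D/D'$ where $e^t\ge\inf h$. We may therefore define inductively
\[
h_\emptyset=1,\qquad P_1(wa)=\eps\int L_ah_w\,d\bar\nu,\qquad h_{wa}=L_ah_w-P_1(wa).
\]
Then $\|h_w\|\le D$ and $0<h_{wa}\le\tau L_ah_w$. Hence $\int L_ah_w\,d\bar\nu\le\tau^{|w|}\bar\nu[wa]$, which gives the bound on $P_1$.

Let $w_*$ be the action on measures of prefixing by $w$. By (A3), $h\bar\nu=\sum_aa_*(L_ah\,\bar\nu)$, and so
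\[
\bar\nu=\sum_{|w|\le n}P_1(w)\,w_*\bar\nu+\sum_{|w|=n}w_*(h_w\bar\nu).
\]
The last sum has mass at most $\tau^n$. Thus $\bar\nu=\sum_wP_1(w)\,w_*\bar\nu$. In particular $P_1$ is a probability. Iterating this identity $k$ times shows that the first $k$ letters of the concatenation have the required law.
\end{proof}

Give $\cW^\Z$ the product measure $\PP_1=P_1^\Z$, and let $\iota:\cW^\Z\to Y$ be concatenation, with $w_0$ starting at index $0$. The normalisation of $\int\sum_{j<|w_0|}\delta_{F^j\iota(w)}\,d\PP_1$ is $F$-invariant. By Lemma~\ref{lem-regen}, its one-sided marginal is absolutely continuous with respect to $\bar\nu$, so it equals $\bar\nu$ by ergodicity. An invariant measure is determined by this marginal, so the measure is $\nu$.

It follows that $\PP_1$, the map $\pi\circ\iota$ and the return time $\rho(a_0\cdots a_{k-1})=\sum_ir(a_i)$ satisfy (A1). They satisfy (A2) because each word has at least one letter.

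Next we check that $\rho$ inherits (a)--(c) of Theorem~\ref{thm-model}. Put $r_k=\sum_{i<k}r\circ F^i$. For every function $\Phi\ge0$,
\begin{equation} \label{eq-inherit}
\int\Phi(\rho)\,dP_1\le\sum_{k\ge1}\tau^{k-1}\int\Phi(r_k)\,d\nu.
\end{equation}
For (a) use $|r_k|_p\le k|r|_p$, and for (b) use $\nu(r_k>n)\le k\nu(r>n/k)$. For (c), note that $\sum_ag(ay)=1$ and $g(ay)\le e^C\bar\nu[a]$. Hence
\[
\int e^{cr_k^\kappa}\,d\nu\le\int\prod_{i<k}e^{cr^\kappa}\circ F^i\,d\nu\le\Bigl(1+e^C\int(e^{cr^\kappa}-1)\,d\nu\Bigr)^k,
\]
and the last bracket is less than $\tau^{-1}$ for small $c$.

\subsection{The cutting step} \label{sec-cut}

From here on we call the elements of $\cW$ letters. Write $\rho_i=\rho(w_i)$, let $\bar\rho$ be the mean of $\rho$, and put $Q=32\bar\rho$. Define $X_0=0$ and $X_{i+1}-X_i=\rho_i-Q$. We call $i\in\Z$ a \emph{cut} if $X_j\ge X_i$ for all $j<i$ and $X_j\le X_i$ for all $j>i$. Equivalently,
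\begin{equation} \label{eq-cut}
\rho_{i-n}+\dots+\rho_{i-1}\le Qn\quad\text{and}\quad\rho_i+\dots+\rho_{i+n-1}\le Qn\qquad\text{for all $n\ge1$.}
\end{equation}
The two conditions are independent. By the maximal ergodic inequality, each fails with probability at most $\bar\rho/Q$. So $0$ is a cut with probability $q>0$, and almost surely there are infinitely many cuts in both directions.

Let $\cB$ be the set of finite strings $b=(w_0,\dots,w_{k-1})$ such that
\begin{itemize}
\parskip=-2pt
\item $X_0\ge X_j\ge X_k$ for $0\le j\le k$, and
\item no $i$ with $0<i<k$ satisfies $X_j\ge X_i$ for $0\le j<i$ and $X_j\le X_i$ for $i<j\le k$.
\end{itemize}
We call these \emph{blocks}, and put $P(b)=\prod_iP_1(w_i)$, $R(b)=\sum_i\rho_i$ and $k(b)=k$.

\begin{prop} \label{prop-iid}
Given that $0$ is a cut, the strings between consecutive cuts are i.i.d.\ with law $P$.
\end{prop}

\begin{proof}
Consider the event that $0$ is a cut and the next $n$ strings are $b_1,\dots,b_n$. It occurs if and only if these strings are blocks, the letters from $0$ onwards spell $b_1\cdots b_n$, the first condition in~\eqref{eq-cut} holds at $0$, and the second holds at the end of $b_n$. The last three requirements involve disjoint sets of letters, so the probability is $q\prod_iP(b_i)$. The conditioned measure is invariant under the shift to the next cut, which gives the two-sided statement.
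\end{proof}

Let $\Omega=\cB^\Z$ and $\PP=P^\Z$. Define $\pi$ on $\Omega$ by concatenating blocks and applying the map of Subsection~\ref{sec-regen}. By Kac's formula, (A1) holds with $\bar R=\bar\rho/q$.

\begin{proof}[Proof of Theorem~\ref{thm-model}]
We first verify~\eqref{eq-E}. Let the common blocks $\omega_j,\dots,\omega_{k-1}$ consist of the letters $w_u,\dots,w_{u'-1}$, and suppose that time $\ell$ falls within the letter $w_t$. Both $u$ and $u'$ are cuts, so by~\eqref{eq-cut},
\[
\ell-T_j\le\rho_u+\dots+\rho_t\le Q(t-u+1),\qquad T_k-\ell\le\rho_t+\dots+\rho_{u'-1}\le Q(u'-t).
\]
Thus the two sequences agree for at least $Q^{-1}\min\{\ell-T_j,T_k-\ell\}-1$ letters on each side of $w_t$. Now (A2) gives~\eqref{eq-E} with $\theta=\gamma^{1/Q}$.

It remains to estimate the tails. We claim that every block satisfies
\begin{equation} \label{eq-length}
R/Q\le k\le1+4R/Q.
\end{equation}
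The first inequality is $X_k\le X_0$. For the second, let $0<i<k$. By the definition of $\cB$, one of the letters $w_{i-1},w_i$ lies in a subinterval of the block on which the average of $\rho$ exceeds $Q$. Such intervals therefore cover at least $(k-1)/2$ letters. The covering fact gives $2R\ge Q(k-1)/2$, which proves the claim.

Under $\PP_1$, consider the event that $w_0$ lies in a block with $n<R\le2n$. By Kac's formula and~\eqref{eq-length}, its probability is
\[
q\,\E(k\,1_{\{n<R\le2n\}})\ge q\,(n/Q)\,\PP(n<R\le2n).
\]
On this event the block is contained in $\{|i|\le8n/Q\}$, again by~\eqref{eq-length}. Therefore
\begin{equation} \label{eq-tail}
\PP(n<R\le2n)\le\frac{Q}{qn}\,D_n,\qquad D_n=\PP_1\Bigl(\sum_{|i|\le8n/Q}\rho_i>n\Bigr).
\end{equation}
The sum in $D_n$ has mean at most $n/2+\bar\rho$, so classical large deviation bounds for i.i.d.\ sums apply. If $\rho\in L^p$, then $\sum_nn^{p-2}D_n<\infty$ by~\cite{BK}. If $P_1(\rho>n)=O(n^{-\beta})$, then $D_n=O(n^{1-\beta})$, and if $e^{c\rho^\kappa}\in L^1$, then $D_n=O(e^{-c'n^\kappa})$ for some $c'>0$; see~\cite{Nagaev}. Inserting these bounds in~\eqref{eq-tail} gives (a), (b) and (c) for $R$.
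\end{proof}

\subsection{Decomposition of the induced observable} \label{sec-decomp}

Fix any exponential model and a H\"older observable $v$ of mean zero. Let $\mathcal F_j=\sigma(\omega_i:i\le j)$ and put $\xi=\E(V\,|\,\omega_0)$. Then $\E\xi=0$ and $|\xi|\le|v|_\infty R$.

\begin{prop} \label{prop-decomp}
We have $V=\xi+m+\chi\circ F-\chi$, where $m$ and $\chi$ are bounded, $m$ is $\mathcal F_0$-measurable, and $\E(m\,|\,\mathcal F_{-1})=0$.
\end{prop}

\begin{proof}
Let $\eta$ be the H\"older exponent of $v$. If $\omega_i=\omega_i'$ for $|i|\le s$, then by~\eqref{eq-E},
\[
|V(\omega)-V(\omega')|\le C'\sum_{\ell<R}\bigl(\theta^{\eta(s+\ell)}+\theta^{\eta(s+R-\ell)}\bigr)\le C''\theta^{\eta s},
\]
where $C''$ does not depend on $R$. So $\psi=V-\xi$ is bounded, has mean zero, and is within $C''\theta^{\eta s}$ of its conditional expectation given $\omega_{-s},\dots,\omega_s$. Write $\psi_i=\psi\circ F^i$ and $\E_j=\E(\cdot\,|\,\mathcal F_j)$. By independence, the terms of
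\[
\chi=\sum_{i<0}(\psi_i-\E_{-1}\psi_i)-\sum_{i\ge0}\E_{-1}\psi_i,\qquad m=\sum_{i\in\Z}(\E_0\psi_i-\E_{-1}\psi_i)
\]
are $O(\theta^{\eta|i|})$ in $L^\infty$. A direct computation gives $\chi\circ F-\chi=\psi-m$.
\end{proof}

\begin{prop} \label{prop-start}
One can couple a point $x$ of law $\mu$ with a point $\omega$ of law $\PP$ so that $\sup_n|S_n(x)-S_n(\pi\omega)|<\infty$ almost surely.
\end{prop}

\begin{proof}
By (A1), we can take $x=f^\ell\pi\omega'$, where $\omega'$ has law $\bar R^{-1}R\,d\PP$ and $\ell$ is uniform in $[0,R(\omega_0'))$. The coordinates $\omega_i'$, $i\ge1$, are still i.i.d. Put $\omega_i=\omega'_{i+1}$ for $i\ge0$, and give $\omega$ an independent past. Then $|S_n(x)-S_n(\pi F\omega')|\le2|v|_\infty R(\omega_0')$. Also $S_n(\pi F\omega')-S_n(\pi\omega)$ is bounded, by~\eqref{eq-E} with $j=0$ and $k\to\infty$.
\end{proof}

So from now on we work on $(\Omega,\PP)$ and write $S_n$ for $S_n\circ\pi$. Put
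\[
\Xi_k=\sum_{i<k}\xi\circ F^i,\qquad M_k=\sum_{i<k}m\circ F^i,\qquad N(t)=\max\{k:T_k\le t\}.
\]
Then $N(n)\le n$ and $N(n)/n\to1/\bar R$ almost surely. Let $R_n^*=R(\omega_{N(n)})$ be the length of the block in progress at time $n$. By Proposition~\ref{prop-decomp},
\begin{equation} \label{eq-S}
S_n=\Xi_{N(n)}+M_{N(n)}+O(R_n^*).
\end{equation}
Define $U(t)$ for $t\ge0$ by $U(T_k)=\Xi_k$ and linear interpolation. This process has Lipschitz constant at most $|v|_\infty$, and it starts afresh at each $T_k$.

\begin{lemma} \label{lem-renewal}
\textup{(a)} $R_n^*=O_P(1)$. Consequently,
\begin{equation} \label{eq-SU}
U(n)=\Xi_{N(n)}+O_P(1),\qquad S_n=U(n)+O_P(\sqrt n).
\end{equation}
\textup{(b)} For each $n$ there is a copy $U'$ of $U$, independent of $U(n)$, such that
\[
|U(n+t)-U(n)-U'(t)|\le2|v|_\infty R_n^*\qquad\text{for all $t\ge0$.}
\]
\textup{(c)} For each $\eps>0$, $\ \sup_n\PP\bigl(\max_{t\le H}|U(n+t)-U(n)|>\eps H\bigr)\to0$ as $H\to\infty$.
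\end{lemma}

\begin{proof}
Summing over the age $i$ of the current block,
\[
\PP(R_n^*>L)\le\sum_{i\ge0}\PP(R>\max\{L,i\})=\E(R\,1_{\{R>L\}}).
\]
So $R_n^*$ is tight. Now~\eqref{eq-SU} follows from~\eqref{eq-S}, since $\max_{k\le n}|M_k|=O_P(\sqrt n)$ by Doob's inequality.

For (b), take $U'(t)=U(T+t)-U(T)$ with $T=T_{N(n)+1}$. Here $N(n)+1$ is a stopping time and $0<T-n\le R_n^*$. Part (c) follows from (a) and (b), because $U(t)/t\to0$ almost surely by the strong law of large numbers.
\end{proof}

\subsection{Completion of the proofs} \label{sec-complete}

The difficulty in the next lemma is that $\xi$ and $R$ are dependent, and that $N(n)$ may fluctuate by much more than $\sqrt n$. We avoid it by resampling only blocks of bounded length.

\begin{lemma} \label{lem-key}
Suppose that $d=1$ and $\xi\notin L^2$. Then $\sup_a\PP(|U(n)-a|\le K\sqrt n)\to0$ for every $K>0$.
\end{lemma}

\begin{proof}
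Fix a large $L$ and call a block \emph{short} if $R\le L$. Let $k=[n/(2\bar R)]$. Form $\omega'$ from $\omega$ by replacing each short block among $\omega_0,\dots,\omega_{k-1}$ with an independent block conditioned to be short. In this proof, primes denote quantities computed from $\omega'$.

Given the positions of the replaced blocks and all the other blocks, $\omega$ and $\omega'$ are independent and identically distributed. By Jensen's inequality, for every $a$,
\begin{equation} \label{eq-sym}
\PP(|U(n)-a|\le K\sqrt n)^2\le\PP(|U(n)-U'(n)|\le2K\sqrt n).
\end{equation}

Both $\Xi_k-\Xi_k'$ and $T_k-T_k'$ are sums of $k$ bounded symmetric i.i.d.\ random variables. Hence $T_k-T_k'=O_P(\sqrt n)$, and
\[
n^{-1/2}(\Xi_k-\Xi_k')\to_dN(0,\sigma_L^2),\qquad\sigma_L^2=\bar R^{-1}\,\PP(R\le L)\operatorname{Var}(\xi\,|\,R\le L).
\]
With probability tending to one, $T_k\le n$ and $T_k'\le n$. In that case
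\[
U(n)-U'(n)=\Xi_k-\Xi_k'+\widetilde U(n-T_k)-\widetilde U(n-T_k'),
\]
where $\widetilde U=U\circ F^k$ is built from the common blocks $\omega_k,\omega_{k+1},\dots$. This process is independent of $(T_k,T_k')$. Conditioning on that pair and applying Lemma~\ref{lem-renewal}(c), we find that $n^{-1/2}(\widetilde U(n-T_k)-\widetilde U(n-T_k'))\to0$ in probability.

So the right side of~\eqref{eq-sym} converges to $\PP(|N(0,\sigma_L^2)|\le2K)$. Since $\xi\in L^1\setminus L^2$, we have $\sigma_L\to\infty$ as $L\to\infty$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
An exponential model exists by Theorem~\ref{thm-model}. Since $V-\xi$ is bounded, $V\in L^2$ if and only if $\xi\in L^2$. Cases (a) and (b) clearly exclude each other.

If $\xi\notin L^2$, we apply Lemma~\ref{lem-key} to a coordinate of $\xi$ with infinite variance. Together with~\eqref{eq-SU}, this gives (b).

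If $\xi\in L^2$, then $(\xi+m)\circ F^i$ is a stationary ergodic sequence of square-integrable martingale differences. So $\Xi_k+M_k$ satisfies the FCLT~\cite{Billingsley}. By~\eqref{eq-S}, the tightness of $R_n^*$ and the convergence $N(n)/n\to1/\bar R$, case (a) holds with
\[
\Sigma=\bar R^{-1}\,\E\bigl((\xi+m)(\xi+m)^T\bigr).
\]
If $c^T\Sigma c=0$, then $c\cdot(\xi+m)=0$, so $c\cdot S_n$ is tight by~\eqref{eq-S}. A tight cocycle over a probability preserving map is a measurable coboundary~\cite{AW}. The converse is immediate.
\end{proof}

\begin{rmk} \label{rmk-L2}
If $R\in L^2$, then $\xi\in L^2$ for every H\"older $v$, and $\max_{k\le n}R(\omega_k)=o(\sqrt n)$ almost surely. So~\eqref{eq-S} gives the FCLT, recovering that part of~\cite{MV}.
\end{rmk}

For Theorem~\ref{thm-iid} we have to undo the random time change. Let $d=1$ and $k_n=[n/\bar R]$.

\begin{lemma} \label{lem-time}
Let $b_n\to\infty$. If either $U(n)/b_n$ or $\Xi_{k_n}/b_n$ is tight along a subsequence, then $(U(n)-\Xi_{k_n})/b_n\to0$ in probability along that subsequence.
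\end{lemma}

\begin{proof}
Throughout, $n$ runs along the subsequence.

Suppose first that $\Xi_{k_n}/b_n$ is tight. Passing to a further subsequence, we may assume that it converges in distribution. By Skorokhod's theorem on random walks~\cite[Theorem~16.14]{Kallenberg}, the processes $\Xi_{[k_nt]}/b_n$ converge in the $J_1$ topology to a L\'evy process. This limit is almost surely continuous at $t=1$, and $N(n)/k_n\to1$. Hence $(\Xi_{N(n)}-\Xi_{k_n})/b_n\to0$ in probability, and~\eqref{eq-SU} gives the result.

Now suppose that $U(n)/b_n$ is tight. It suffices to show that $\Xi_{k_n}/b_n$ is tight. All bounds below are uniform in $0\le j\le n$.

By Lemma~\ref{lem-renewal}(b), $U(j)+U'(n-j)=O_P(b_n)$ with independent summands. Conditioning on the second summand shows that $U(j)-u_j=O_P(b_n)$, where $u_j$ is a median of $U(j)$. Using Lemma~\ref{lem-renewal}(b) again, there is a constant $L$ such that
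\[
|u_n|\le Lb_n,\qquad|u_{i+j}-u_i-u_j|\le Lb_n\quad\text{for $i+j\le n$.}
\]
Let $u^*=\max_{j\le n}|u_j|$, attained at $j$. One of $j$ and $n-j$, say $i$, is at most $n/2$, and $|u_i|\ge u^*-2Lb_n$. Then
\[
2(u^*-2Lb_n)\le|u_{2i}|+Lb_n\le u^*+Lb_n,
\]
so $u^*\le5Lb_n$. We conclude that $U(j)=O_P(b_n)$.

Stop the process at the first $k$ with $|\Xi_k|>2Kb_n$. Since $U$ starts afresh at $T_k$,
\[
\PP\Bigl(\max_{k\le N(n)}|\Xi_k|>2Kb_n\Bigr)\,\min_{j\le n}\PP(|U(j)|\le Kb_n)\le\PP(|U(n)|>Kb_n).
\]
Hence $\max_{k\le N(n)}|\Xi_k|=O_P(b_n)$. As $N(n)/k_n\to1$, both $\Xi_{\lfloor k_n/2\rfloor}$ and $\Xi_{\lceil k_n/2\rceil}$ are $O_P(b_n)$. Adding independent copies of these shows that $\Xi_{k_n}=O_P(b_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-iid}]
Suppose that $\xi\in L^2$, and take $\zeta_i$ normal with variance $\bar R\,\Sigma$. If $\Sigma>0$, both parts follow from the CLT and the convergence of types theorem. If $\Sigma=0$, then $S_n$ is tight and both parts are trivial.

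Suppose that $\xi\notin L^2$, and take $\zeta_i=\xi\circ F^{i-1}$. If $S_n/b_n$ is tight along a subsequence, then $b_n/\sqrt n\to\infty$ along it by Theorem~\ref{thm-main}(b). If instead $\Xi_{k_n}/b_n$ is tight, then so is $U(n)/b_n$ by Lemma~\ref{lem-time}, and $b_n/\sqrt n\to\infty$ by Lemma~\ref{lem-key}. In both cases,~\eqref{eq-SU} and Lemma~\ref{lem-time} give $(S_n-\Xi_{k_n})/b_n\to0$ in probability. This proves (a).

For (b) we use the classical argument for mixing sequences~\cite{IL}. Let $Z$ be the limit. Again $b_n/\sqrt n\to\infty$, so $(U(n)-a_n)/b_n\to_dZ$. Fix $k\ge2$. Applying Lemma~\ref{lem-renewal}(b) repeatedly gives
\[
(U(kn)-ka_n)/b_n\to_dZ_1+\dots+Z_k,
\]
where the $Z_i$ are independent copies of $Z$. Also $(U(kn)-a_{kn})/b_{kn}\to_dZ$. By convergence of types, $Z_1+\dots+Z_k$ has the same type as $Z$ for each $k$. So $Z$ is stable.
\end{proof}

\section{Proof of the results on diffeomorphisms} \label{sec-diffeo}

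\subsection{Symbolic dynamics} \label{sec-coding}

Fix $\lambda>0$ such that all Lyapunov exponents of $\mu$ have modulus greater than $2\lambda$. The Pesin block $\Lambda_{\eps,K}$ is the set of Oseledets regular points $x$ such that
\[
\max\bigl\{\|Df^k|_{E^s(f^nx)}\|,\ \|Df^{-k}|_{E^u(f^nx)}\|\bigr\}\le Ke^{-\lambda k+\eps|n|}\qquad\text{for all $n\in\Z$, $k\ge0$.}
\]

We use the coding of Sarig~\cite{Sarig13} for surfaces and Ben Ovadia~\cite{BO} in any dimension. It provides a two-sided topological Markov shift $\sigma:X\to X$ on countably many symbols, and a map $\Pi:X\to M$ with $\Pi\circ\sigma=f\circ\Pi$. This map is H\"older for the metric $e^{-\min\{|n|:\,x_n\ne x_n'\}}$, and the following hold.
\begin{itemize}
\item[(C1)] $\mu=\Pi_*\mu_X$ for an ergodic invariant measure $\mu_X$, and $\Pi$ preserves the entropy of every invariant probability measure on $X$.
\item[(C2)] There is an invariant splitting $T_{\Pi x}M=E^s(x)\oplus E^u(x)$ that is H\"older in $x\in X$. Vectors in $E^s(x)$ decay exponentially in forward time, and vectors in $E^u(x)$ in backward time.
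\item[(C3)] There is $\eps>0$ such that for each $K$ there is a finite set $A$ of symbols with $x_0\in A$ for $\mu_X$-a.e.\ $x\in\Pi^{-1}\Lambda_{\eps,K}$.
\end{itemize}
Property (C3) is the bornological property established by Buzzi, Crovisier \& Sarig~\cite{BCS}. We need it only for Theorem~\ref{thm-converse}.

We restrict $X$ to the irreducible component that carries $\mu_X$. By (C2), the map $\widehat\Pi(x)=(\Pi x,E^s(x),E^u(x))$ is a H\"older semiconjugacy from $\sigma$ to $\hat f$, and it takes $\mu_X$ to $\hat\mu$.

\begin{proof}[Proof of Theorem~\ref{thm-diffeo}]
If $\mu$ is an equilibrium state for a H\"older potential, let $\phi$ be the lift of that potential to $X$. If $\mu$ is SRB, let $\phi(x)=-\log|\det Df|_{E^u(x)}|$. In both cases $\phi$ is bounded and H\"older. By (C1), and Ruelle's inequality in the SRB case, $\mu_X$ is an equilibrium measure for $\phi$, with finite pressure.

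Such measures are described by Buzzi \& Sarig~\cite{BS}; see~\cite{Sarig11} for the passage to one-sided shifts. The one-sided marginal of $\mu_X$ has inverse Jacobian $e^{\phi^+}h/h\circ\sigma$, where $\phi^+$ is H\"older and $\log h$ is uniformly H\"older on $1$-cylinders. Hence there are $C\ge1$ and $\gamma\in(0,1)$ such that the inverse Jacobian $g_n$ of $\sigma^n$ satisfies
\begin{equation} \label{eq-dist}
|\log g_n(x)-\log g_n(x')|\le C\gamma^s\qquad\text{if $x_i=x_i'$ for $0\le i\le n+s$, where $s\ge0$.}
\end{equation}

Fix a symbol $o$ with $\mu_X[o]>0$. Let $\cA$ be the set of first return loops at $o$, and let $r$ be the length of a loop. Identify $[o]$ with $\cA^\Z$ up to a null set, let $\nu=\mu_X(\cdot\,|\,[o])$, and let $\pi=\widehat\Pi$. Then (A1) is Kac's formula, (A2) follows from the H\"older continuity of $\widehat\Pi$, and (A3) follows from~\eqref{eq-dist}. This is a tower model for $(\hat f,\hat\mu)$, and it projects to one for $(f,\mu)$.
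\end{proof}

Apply Subsection~\ref{sec-regen} to this tower model, and call the result $(\Omega,\PP,R,\pi)$. Each $\omega\in\Omega$ spells a path in $X$, and the law of this path is absolutely continuous with respect to $\mu_X$. If $\omega_i=\omega_i'$ for $j\le i<k$, then the two paths agree on $[T_j,T_k)$. Since $\widehat\Pi$ is H\"older,~\eqref{eq-E} holds. So this model is already exponential, and we use it below without cutting.

\subsection{An observable that detects long returns} \label{sec-detect}

Choose $L>0$ with $\|Df^{\pm1}\|\le e^L$. Take $\eps$ from (C3), and choose $\kappa>0$ with $(L+2\lambda)\kappa\le\min\{\lambda,\eps\}$. By the Oseledets theorem, we can fix $n_0$ so that the compact set
\[
B=\bigl\{(x,E,E')\in\widehat M:\ \max\{\|Df^{n_0}|_E\|,\|Df^{-n_0}|_{E'}\|\}\ge e^{-2\lambda n_0}\bigr\}
\]
has $\hat\mu(B)<\kappa/4$. Choose a smooth function $u$ with $1_B\le u\le1$ and $\int u\,d\hat\mu<\kappa/4$. We define $v_*=u-\int u\,d\hat\mu$.

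If the splitting extends continuously to the support of $\mu$, then the set of $x$ in the support with $(x,E^s(x),E^u(x))\in B$ is compact. In that case we choose $u$ to be a function on $M$. The inequality $u\ge1_B$ then holds $\hat\mu$-a.e., which is all that we use.

\begin{prop} \label{prop-Pesin}
For each $H>0$ there is $K>0$ such that the following holds for $\hat\mu$-a.e.\ $z=(x,E^s(x),E^u(x))$. If $\sum_{t\in I}u(\hat f^tz)\le\kappa|I|+2H$ for all finite intervals $I\subset\Z$ containing $0$, then $x\in\Lambda_{\eps,K}$.
\end{prop}

\begin{proof}
Let $n\in\Z$ and $k\ge0$. During $[n,n+k)$, the orbit of $z$ visits $B$ at most $\kappa(|n|+k+1)+2H$ times. Some residue class modulo $n_0$ contains at most a fraction $1/n_0$ of these visits.

Split $[n,n+k)$ into intervals of length $n_0$ starting in this class, and two shorter end pieces. Over an interval that starts outside $B$, the stable subspace contracts by $e^{-2\lambda n_0}$. On the remaining pieces it grows by at most $e^L$ per step. Therefore
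\[
\log\|Df^k|_{E^s(f^nx)}\|\le-2\lambda k+(L+2\lambda)\bigl(2n_0+\kappa(|n|+k+1)+2H\bigr).
\]
By the choice of $\kappa$, this is at most $-\lambda k+\eps|n|+\log K$ for a suitable $K$. The estimate for $E^u$ is symmetric.
\end{proof}

\begin{lemma} \label{lem-detect}
Let $\xi$ be the function in Proposition~\ref{prop-decomp} for the observable $v_*$. There are a constant $C$ and a function $J\in L^2$ such that $R\le C(|\xi|+J+1)$.
\end{lemma}

\begin{proof}
Write $u_t=u(\hat f^t\pi\omega)$ for $t\in\Z$, and $R=R(\omega_0)$. Consider the conditions
\begin{equation} \label{eq-outside}
\sum_{-j\le t<0}u_t\le\kappa j+H,\qquad\sum_{R\le t<R+j}u_t\le\kappa j+H\qquad\text{for all $j\ge1$.}
\end{equation}
By the ergodic theorem, they hold with positive probability when $H$ is large. Since $u\circ\widehat\Pi$ is H\"older, replacing $\omega_0$ by any other word changes these sums by at most a fixed constant. So we can enlarge $H$ so that~\eqref{eq-outside} holds with positive probability on $\{\omega_0=w\}$, for every $w$ with $P_1(w)>0$.

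For this $H$, take $K$ from Proposition~\ref{prop-Pesin} and $A$ from (C3). Let $J(w)$ be the number of times that the path spelled by $w$ visits $A$.

Take a typical $\omega$ satisfying~\eqref{eq-outside}. Let $t\in[0,R)$ be a time at which the path is not in $A$. By (C3) and Proposition~\ref{prop-Pesin}, $t$ lies in an interval $I$ with $\sum_{i\in I}u_i>\kappa|I|+2H$. By~\eqref{eq-outside}, the average of $u_i$ over $I\cap[0,R)$ exceeds $\kappa$. The covering fact now gives $2\sum_{0\le t<R}u_t\ge\kappa(R-J)$. Hence
\[
V(\omega)\ge\tfrac12\kappa(R-J)-\tfrac14\kappa R=\tfrac14\kappa R-\tfrac12\kappa J.
\]
Since $V-\xi$ is bounded, $R\le C(|\xi|+J+1)$ at $\omega$. Both sides depend only on $\omega_0$, so the inequality holds for every word of positive probability.

It remains to show that $J\in L^2$. We may discard from $A$ the symbols of measure zero. By~\eqref{eq-dist}, given an initial path ending at a symbol $b$, the law of the future is comparable with $\mu_X(\cdot\,|\,[b])$, uniformly in the path. Since $A$ is finite, there are $n_1\ge1$ and $c>0$ such that after each visit to $A$ the path reaches $o$ within $n_1$ steps with conditional probability at least $c$. So the number of visits to $A$ in one loop has exponential tails. The argument for~\eqref{eq-inherit}, with this number in place of $r$, gives $J\in L^2$.
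\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-converse}]
If $v_*$ satisfies the CLT, then $\xi\in L^2$ by Theorem~\ref{thm-main}, so $R\in L^2$ by Lemma~\ref{lem-detect}. Thus (i) implies (ii). By Theorem~\ref{thm-model}(a) and Remark~\ref{rmk-L2}, (ii) implies (iii). Clearly (iii) implies (i). When $v_*$ is a function on $M$, the same implications hold for $(f,\mu)$, because a tower model for $\hat f$ projects to one for $f$.
\end{proof}

\section{Examples} \label{sec-example}

The first two examples are applications. The last two show that the statements in Section~\ref{sec-main} cannot be strengthened in the most obvious ways.

\begin{examp} \label{ex-standard}
Let $f$ be an area-preserving $C^{1+\alpha}$ diffeomorphism of a closed surface. By Pesin~\cite{Pesin}, the set with nonzero Lyapunov exponents is, up to a null set, an at most countable union of ergodic components of positive area. Normalised area $\mu$ on any such component satisfies (S). No assumption about elliptic islands, or about the time spent near them, is needed.

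For instance, let $\mu$ be such a component for the standard map, and let $S_n$ be the change in momentum after $n$ steps, minus its mean. Then exactly one of three things happens:
\begin{itemize}
\parskip=-2pt
\item $S_n$ is tight;
\item $S_n/\sqrt n$ converges to a nondegenerate normal law;
\item $|S_n|/\sqrt n\to\infty$ in probability.
\end{itemize}
In particular, unbounded subdiffusion is impossible, and so is diffusion at rate $\sqrt n$ with a non-Gaussian limit. If the Green--Kubo series converges, the CLT holds.
\end{examp}

\begin{examp} \label{ex-flower}
The examples in~\cite[Section~4]{MV} include intermittent baker's transformations, Bunimovich flowers and dispersing billiards with flat points. For flowers it is asked there whether the contraction along stable manifolds is strong enough for the quotienting step to be carried out on its own.

Theorem~\ref{thm-model} shows that it is, once the tower is changed. In an exponential model,~\eqref{eq-E} says that H\"older observables on $M$ lift to functions on the tower that are H\"older with respect to the number of iterates of $f$. Sinai's lemma therefore makes them cohomologous, through a bounded function, to H\"older functions of the future alone. The new tower keeps the moments and tail bounds of the old one. Its base maps to $M$ but need not be a subset of $M$, which makes no difference to the laws of Birkhoff sums.
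\end{examp}

\begin{examp} \label{ex-skew}
Hyperbolicity cannot be dropped. Let $f(x,y)=(x+\alpha,y+x)$ on the torus, with $\alpha$ an irrational of bounded type, and let $v=\cos2\pi y$. The map is ergodic for area, and $\int v\;v\circ f^n=0$ for $n\ge1$, so $\int S_n^2=n/2$. On the other hand $S_n$ is the real part of a quadratic Weyl sum, and $|S_n|_\infty=O(\sqrt n)$ by~\cite{HL}. Every limit law of $S_n/\sqrt n$ therefore has compact support and variance $\frac12$, so it is not normal. Taking the product with a hyperbolic toral automorphism gives an example with positive entropy.
\end{examp}

\begin{examp} \label{ex-gap}
Bounded variance does not imply the FCLT, and it does not identify $\Sigma$. Let $M=\{\pm1\}^\Z$ with the shift and $v(x)=x_0$. Let $\mu$ be the stationary law obtained by concatenating independent blocks, each consisting of $k$ symbols $+1$ followed by $k$ symbols $-1$, where $k$ has probability proportional to $k^{-3}$. The blocks give an exponential model with $V=0$, so the CLT holds with $\Sigma=0$.

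The block containing the origin has parameter $k$ with probability comparable to $k^{-2}$. Hence $\int S_n^2\,d\mu$ is comparable to $\sum_kk^{-2}\min\{k,n\}^2$, and so to $n$. Moreover, with probability bounded away from zero, a block with $k\ge\sqrt n$ is completed before time $n$. So $W_n$ does not converge uniformly to zero.
\end{examp}

\begin{thebibliography}{99}
\small
\itemsep=0pt

\bibitem{AW} J.~Aaronson and B.~Weiss. Remarks on the tightness of cocycles. \emph{Colloq. Math.} \textbf{84/85} (2000) 363--376.

\bibitem{AFLV} J.~F. Alves, J.~M. Freitas, S.~Luzzatto and S.~Vaienti. From rates of mixing to recurrence times via large deviations. \emph{Adv. Math.} \textbf{228} (2011) 1203--1236.

\bibitem{AMM} J.~F. Alves, J.~S. Matias and I.~Melbourne. Martingale methods for maximal large deviations and Young towers. arXiv:2605.05968.

\bibitem{BK} L.~E. Baum and M.~Katz. Convergence rates in the law of large numbers. \emph{Trans. Amer. Math. Soc.} \textbf{120} (1965) 108--123.

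\bibitem{BO} S.~Ben Ovadia. Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds. \emph{J. Mod. Dyn.} \textbf{13} (2018) 43--113.

\bibitem{Billingsley} P.~Billingsley. \emph{Convergence of Probability Measures}. Second edition, Wiley, 1999.

\bibitem{BCS} J.~Buzzi, S.~Crovisier and O.~Sarig. Strong positive recurrence and exponential mixing for diffeomorphisms. arXiv:2501.07455.

\bibitem{BS} J.~Buzzi and O.~Sarig. Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps. \emph{Ergodic Theory Dynam. Systems} \textbf{23} (2003) 1383--1400.

\bibitem{Chen} X.~Chen. Limit theorems for functionals of ergodic Markov chains with general state space. \emph{Mem. Amer. Math. Soc.} \textbf{139} (1999), no.~664.

\bibitem{CDKM} C.~Cuny, J.~Dedecker, A.~Korepanov and F.~Merlev\`ede. Rates in almost sure invariance principle for nonuniformly hyperbolic maps. arXiv:2307.12714.

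\bibitem{EJ} C.-G. Esseen and S.~Janson. On moment conditions for normed sums of independent variables and martingale differences. \emph{Stochastic Process. Appl.} \textbf{19} (1985) 173--182.

\bibitem{FV} N.~Fleming-V\'azquez. Rates of convergence in the multivariate weak invariance principle for nonuniformly hyperbolic maps. arXiv:2503.16358.

\bibitem{Gordin} M.~I. Gordin. The central limit theorem for stationary processes. \emph{Soviet Math. Dokl.} \textbf{10} (1969) 1174--1176.

\bibitem{G04} S.~Gou\"ezel. Central limit theorem and stable laws for intermittent maps. \emph{Probab. Theory Related Fields} \textbf{128} (2004) 82--122.

\bibitem{G10} S.~Gou\"ezel. Characterization of weak convergence of Birkhoff sums for Gibbs--Markov maps. \emph{Israel J. Math.} \textbf{180} (2010) 1--41.

\bibitem{HL} G.~H. Hardy and J.~E. Littlewood. Some problems of Diophantine approximation II. \emph{Acta Math.} \textbf{37} (1914) 193--239.

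\bibitem{IL} I.~A. Ibragimov and Yu.~V. Linnik. \emph{Independent and Stationary Sequences of Random Variables}. Wolters-Noordhoff, 1971.

\bibitem{Kallenberg} O.~Kallenberg. \emph{Foundations of Modern Probability}. Second edition, Springer, 2002.

\bibitem{K18} A.~Korepanov. Rates in almost sure invariance principle for dynamical systems with some hyperbolicity. \emph{Comm. Math. Phys.} \textbf{363} (2018) 173--190.

\bibitem{MV} I.~Melbourne and P.~Varandas. A note on statistical properties for nonuniformly hyperbolic systems with slow contraction and expansion. \emph{Stoch. Dyn.} \textbf{16} (2016) 1660012.

\bibitem{Nagaev} S.~V. Nagaev. Large deviations of sums of independent random variables. \emph{Ann. Probab.} \textbf{7} (1979) 745--789.

\bibitem{Peligrad} M.~Peligrad. On the CLT for stationary Markov chains with trivial tail sigma field. \emph{Electron. Commun. Probab.} \textbf{28} (2023).

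\bibitem{Pesin} Ya.~B. Pesin. Characteristic Lyapunov exponents and smooth ergodic theory. \emph{Russian Math. Surveys} \textbf{32} (1977) 55--114.

\bibitem{Sarig11} O.~Sarig. Bernoulli equilibrium states for surface diffeomorphisms. \emph{J. Mod. Dyn.} \textbf{5} (2011) 593--608.

\bibitem{Sarig13} O.~Sarig. Symbolic dynamics for surface diffeomorphisms with positive entropy. \emph{J. Amer. Math. Soc.} \textbf{26} (2013) 341--426.

\bibitem{Serfling} R.~J. Serfling. Moment inequalities for the maximum cumulative sum. \emph{Ann. Math. Statist.} \textbf{41} (1970) 1227--1234.

\bibitem{SZ} A.-S. Sznitman and M.~Zerner. A law of large numbers for random walks in random environment. \emph{Ann. Probab.} \textbf{27} (1999) 1851--1869.

\bibitem{Young98} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. \emph{Ann. of Math.} \textbf{147} (1998) 585--650.

\bibitem{Young99} L.-S. Young. Recurrence times and rates of mixing. \emph{Israel J. Math.} \textbf{110} (1999) 153--188.

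\end{thebibliography}

\end{document}
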